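# Annealing prepares the SYK Gibbs state in polynomial time at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that slow cooling with a detailed-balance Lindbladian prepares the Gibbs state of the Sachdev–Ye–Kitaev model in polynomial time, with polynomially small trace-distance error, at every fixed temperature. Efficient preparation was previously known only at sufficiently high temperature. As a consequence, a quantum computer can efficiently reach any fixed fraction $1-\varepsilon$ of the ground energy.

## 1. Introduction

Let $N$ be even and fix an even $q\ge4$. Let $\gamma_1,\dots,\gamma_N$ be Hermitian matrices of size $2^{N/2}$ with $\{\gamma_j,\gamma_l\}=2\delta_{jl}$. For a set $I$ of even size put $\Gamma_I=i^{|I|/2}\prod_{j\in I}\gamma_j$, in increasing order. The SYK model is
$$H_{\rm SYK}=\Big(\frac{(q-1)!}{N^{q-1}}\Big)^{1/2}\sum_{|I|=q}g_I\Gamma_I,\qquad \rho_b=\frac{e^{-bH_{\rm SYK}}}{\operatorname{tr}e^{-bH_{\rm SYK}}},$$
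where the $g_I$ are independent standard Gaussians.

**Previous results.** Anschuetz, Chen, Kiani and King [2] gave evidence that low-temperature SYK states are quantumly easy, and left an efficient algorithm open.

- Cai, Zhan and Zlokapa [3] proved a constant Lindbladian gap, and hence efficient preparation, for $q=4$ and inverse temperature $\beta\le1/1000$.
- At every temperature, He [4] determined the free energy, and Schmidhuber and Zlokapa [5] computed local expectations classically for $q=4$. These results do not prepare the state.
- For the ground energy, the algorithms of Hastings and O'Donnell [6] and of Basso, Chen and Dalzell [7] achieve some constant fraction of the optimum.

**New results.** Let $\mathcal L_b$ be the Lindbladian (8) below, which fixes $\rho_b$.

**Theorem 1.** *Fix any $\beta>0$. There is $C=C(q,\beta)$ with the following property. Start from the maximally mixed state, put $n_*=N^{q+2}$, and for $m=1,\dots,n_*$ run $\mathcal L_{m\beta/n_*}$ for time $t_*=N^C$. The output $\sigma$ satisfies*
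$$\mathbb E\|\sigma-\rho_\beta\|_1\le N^{-(q-3)/2+o(1)}.$$
*A quantum computer achieves this bound with polynomially many gates.*

**Corollary.** *For each fixed $\varepsilon>0$, a polynomial-time quantum algorithm outputs a state with $\operatorname{tr}(\sigma H_{\rm SYK})\le(1-\varepsilon)\lambda_{\min}(H_{\rm SYK})$, with probability $1-o(1)$ over the disorder.*

*Proof.* The Gibbs energy is at most $\lambda_{\min}+N\log 2/(2\beta)$. With high probability $\lambda_{\min}\le-cN$ and $\|H_{\rm SYK}\|\le CN$ [2, 4]. Take $\beta$ large. ∎

The error exponent in Theorem 1 is fixed, whereas [3] allows arbitrary accuracy at high temperature. We do not claim a spectral gap or mixing from a worst-case initial state.

**Method.** We adapt the scheme of Adhikari, Brennecke, Xu and Yau [1] for classical $p$-spin models. They control cavity fields by the injective norm of the disorder, handle an arbitrary test function by removing a site, and feed a rough bound into a self-improving inequality.

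Here the test functions are observables that survive a long run of the dynamics, and we show that they are almost uncorrelated with the energy. They depend on the disorder in an uncontrolled way. The central step (Section 4) shows that Gaussian integration by parts nevertheless holds against them. Sections 5 and 6 give the rough bound, and Section 7 improves it.

## 2. Norm estimates

Fix $b\in[0,\beta]$ and write $H=bH_{\rm SYK}=s\sum g_I\Gamma_I$, $Z=\operatorname{tr}e^{-H}$ and $\rho=e^{-H}/Z$. Constants are uniform in $b$, and $N$ is large. *Negligible* means $O(e^{-c\log^2N})$. We write $\sigma(A)=\operatorname{tr}\sigma A$, $\mathrm{ad}=[H,\cdot]$, and $[\cdot,\cdot\}$ for the graded commutator. Put
$$A(z)=e^{zH}Ae^{-zH},\qquad \|A\|_{\rm an}=\sup_{|\operatorname{Re}z|\le a}\|A(z)\|,\qquad \langle A,B\rangle_\rho=\operatorname{tr}(\rho^{1/2}A^\dagger\rho^{1/2}B),$$
where $a\in(0,1/4]$ comes from Lemma 1.

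We use the commutation-index bound of [2]: for fixed even $r$ and every state $\sigma$,
$$\sum_{|I|=r}\sigma(\Gamma_I)^2\le C_rN^{r/2}.\tag{1}$$
It makes $\log Z$ a $C$-Lipschitz function of $g$. Hence $\mathbb EZ^2\le C(\mathbb EZ)^2$, and $\mathbb P(Z<N^{-\zeta}\mathbb EZ)$ is negligible for fixed $\zeta>0$. In particular, negligible events stay negligible under the weight $Z/\mathbb EZ$.

Define
$$V_j=s\sum_{I\ni j}g_I\Gamma_I=-\tfrac12\gamma_j[H,\gamma_j],\qquad Q(z,z')=\frac1N\sum_j\gamma_j(z)\gamma_j(z').$$

**Lemma 1.** *There are $a>0$ and an event $\Omega$ of probability at least $1-e^{-N}$ on which $\|\gamma_j\|_{\rm an}\le2$, $\|V_j\|_{\rm an}\le C$, $\|H\|\le CN$, and*
$$\|[Q(z_1,z_2),Q(z_3,z_4)]\|\le C/N\qquad(|z_l|\le a).\tag{2}$$

*Proof.* It suffices to take $b=\beta$. We use the comparison with commuting variables from [3]. Write $X\prec P$ if $X$ is a sum of terms $c\cdot(\text{monomial in }g)\cdot(\text{word in }\gamma)$, and $P$ is obtained by replacing $c$ by $|c|$ and each $\gamma_j$ by a commuting variable $x_j$. Then $H\prec h:=s\sum g_Ix_I$, and the Leibniz rule gives $[X,X'\}\prec2\nabla P\cdot\nabla P'$.

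Let $x$ be uniform on $\{\pm1\}^N$. The normalized trace of a word has modulus equal to the mean of the corresponding monomial in $x$. Gaussian monomials have nonnegative means. Hence $\mathbb E\|X\|^{2p}\le2^N\mathbb EP^{2p}$.

Let $\Lambda$ be $N^{(q-2)/2}$ times the injective norm of the symmetric tensor of $h$. A net argument and Gaussian concentration give $\mathbb E\Lambda^m\le C^m$ for $m\le4N$ (compare [1, Lemma 6.1]). Suppose $|P|\le\kappa\Lambda^m$ on the cube, with $1\le m\le N$. Taking $p=\lceil N/m\rceil$ gives $\|X\|\le\kappa C^m$ with probability at least $1-e^{-2N}$.

The complex flow $\dot x=2\nabla h$, started in $|x|\le2\sqrt N$, stays in $|x|\le3\sqrt N$ for $|t|\le c/\Lambda$. With $D=2\nabla h\cdot\nabla$, Cauchy's estimates give, on the cube,
$$N^{-1/2}|D^mx|,\ \|\nabla D^mx\|_{\rm op}\le3(C\Lambda)^mm!.$$
Now $\mathrm{ad}^m\gamma_j$ is Hermitian or anti-Hermitian, and $(\mathrm{ad}^m\gamma_j)^2\prec|\nabla D^mx_j|^2$. So $\|\mathrm{ad}^m\gamma_j\|\le C^mm!$ for $2m\le N$. The case $m=1$ bounds $V_j$ and $H=q^{-1}\sum V_j$.

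Likewise $|\nabla(D^{m_1}x\cdot D^{m_2}x)|\le18\sqrt N(C\Lambda)^{m_1+m_2}m_1!m_2!$. So each Taylor coefficient of total order $m\le N$ of the commutator in (2) has norm at most $C^m/N$. For higher orders, both bounds follow from $\|\mathrm{ad}\|\le CN$. Take a union bound and sum the Taylor series. ∎

On an ancilla with basis $|0\rangle,\dots,|N\rangle$, define the *endpoints*
$$E^+(t)=N^{-1/2}\sum_j\gamma_j(it)\otimes|j\rangle\langle0|,\qquad E^-(t)=E^+(t)^\dagger.$$
They are contractions, and $\langle0|E^-(t)E^+(t')|0\rangle=Q(it,it')$. Put $\eta=N^{-2/5}$.

**Lemma 2.** *Work on $\Omega$, with all times in a fixed bounded interval. Let $U$ be a polynomial in endpoints and operators $\gamma_j(it)$, of definite parity and degree $O(\log N)$, with coefficients of total modulus $N^{O(1)}$. If $U$ does not act on the ancilla of an endpoint $E$, then*
$$\|[E,U\}\|\le\eta\|U\|+\text{negligible}.$$

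*Proof.* Map the unit disc conformally onto the strip $|\operatorname{Re}z|<a$, fixing $0$. Truncate the Taylor series of $\gamma_j(z)$ in the disc variable at order $\log^2N$. This approximates $\gamma_j(it)$, up to a negligible error, by an odd operator of degree $O(\log^2N)$ in the $\gamma_l$. After a time translation and possibly an adjoint, we may therefore assume that $E=E^+(0)$ and that $U$ has degree $d=O(\log^3N)$ in the $\gamma_l$.

Let $\alpha_j$ be the automorphism reversing the sign of $\gamma_j$, and let $\mathcal N=\frac12\sum_j(1-\alpha_j)$ be the degree operator. For $x\in[-1,1]$, the map $x^{\mathcal N}$ is an average of automorphisms. Markov's polynomial inequality thus gives $\|\mathcal NU\|\le d^2\|U\|$. Since $[\gamma_j,U\}=\gamma_j(U-\alpha_jU)$,
$$\sum_j[\gamma_j,U\}^\dagger[\gamma_j,U\}=2U^\dagger\mathcal NU+2(\mathcal NU)^\dagger U-2\mathcal N(U^\dagger U).$$
Hence $\|[E,U\}\|^2\le12d^2\|U\|^2/N$. ∎

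## 3. Slow observables

Call a Hermitian $F$ *$\delta$-slow*, for $\delta\le1$, if
$$\|F\|\le1,\qquad\|F\|_{\rm an}\le N,\qquad\max_j\|[F,\gamma_j]\|_\rho\le\delta.$$
Call a measurable $F=F(g)$ *admissible* if it is $N^{-C_0}$-slow on $\Omega$, vanishes off $\Omega$, and has $\rho(F)=0$. The constant $C_0(q,\beta)$ will be taken large. Our main technical result is the following.

**Theorem 2.** *Uniformly in $b\le\beta$ and in admissible $F$,*
$$|\mathbb E\operatorname{tr}(Fe^{-H}H)|\le N^{-(q-3)/2+o(1)}\,\mathbb EZ.$$

### 3.1 Moving a slow observable

This subsection uses only $\|\gamma_j\|_{\rm an}\le C$ and $\|H\|\le CN$. Write $O_*(\delta)$ for a quantity bounded by $N^C\delta^c$, and put $r(A)=\|[F,A]\|_\rho$.

A *thermal word* is a product $\rho^{s_0}A_1\rho^{s_1}\cdots A_n\rho^{s_n}$ with $s_l\ge0$ and $\sum s_l=1$. It equals an average of operators
$$U\rho U',\qquad U=A_1(it_1)\cdots A_J(it_J),\quad U'=A_{J+1}(it_{J+1})\cdots A_n(it_n).\tag{3}$$
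The law of $(J,t)$ depends only on the $s_l$, and $\max|t_l|$ has mean at most $Cn$. To see this, replace two exponents with positive real parts by $s_l+z$ and $s_m-z$, and apply the Poisson formula in the strip where both real parts are nonnegative. On the boundary one of them vanishes. Repeat at most $n$ times.

Hölder's inequality and interpolation of Schatten norms give
$$\|UDU'\|_\rho,\ |\operatorname{tr}(DU\rho U')|\le\|U\|_{\rm an}\|U'\|_{\rm an}\|\rho^aD\rho^a\|_{1/(2a)},$$
$$\|\rho^aD\rho^a\|_{1/(2a)}\le\|D\|^{1-4a}\|D\|_\rho^{4a}.\tag{4}$$
With $M(A)=\max(1,\|A\|_{\rm an})$, the Leibniz rule then gives
$$r(A_1\cdots A_n)\le2n\prod_lM(A_l)\,\max_lr(A_l)^{4a}.\tag{5}$$
Since $s\|g\|_2\le\|H\|$, we get $r(H)=O_*(\delta)$. Therefore $\|F(it)-F\|_\rho\le|t|O_*(\delta)$, and
$$r(A(it))\le r(A)+(1+|t|)M(A)O_*(\delta).\tag{6}$$
Finally,
$$|\operatorname{tr}(FU\rho U')-\langle F,U'U\rangle_\rho|\le M(U)M(U')\big(2r(U)^{4a}+O_*(\delta)\big).\tag{7}$$
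Indeed, the difference equals $\operatorname{tr}([F,U]\rho U')+\int_0^{1/2}\operatorname{tr}([H,F]\rho^{1-v}U'U\rho^v)\,dv$, and (3) and (4) apply.

None of these estimates uses the bound on $\|F\|_{\rm an}$. We will nest them only a bounded number of times, so the exponent $c$ in $O_*$ stays constant.

### 3.2 Theorem 2 implies Theorem 1

We use a sampler of the type introduced in [8, 9]. Put
$$A_j=(2\cosh(\mathrm{ad}/2))^{-1}\gamma_j,\qquad L_j=A_j(-\tfrac14),\qquad R_j=(1+e^{\mathrm{ad}/2})^{-1}(L_j^\dagger L_j).$$
Since $R_j+R_j^\dagger=L_j^\dagger L_j$, the map
$$\mathcal L_b(X)=\sum_j\big(L_j^\dagger XL_j-R_j^\dagger X-XR_j\big)\tag{8}$$
is a Lindbladian in the Heisenberg picture.

On $\Omega$, the multipliers can be cut off smoothly at frequency $CN$ without changing $\mathcal L_b$. Fourier inversion then expresses $L_j$ and $R_j$ through Hamiltonian evolutions of polynomial length and total weight. Thus $e^{t\mathcal L_b}$ can be simulated to error $\varepsilon$ with $\mathrm{poly}(N,t,1/\varepsilon)$ gates, as in [8, 9].

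In the variable $x=\rho^{1/4}X\rho^{1/4}$, the $j$th term of (8) is $A_jxA_j-\{R_j(\frac14),x\}$, and $R_j(\frac14)$ is Hermitian. So $\mathcal L_b$ is self-adjoint for $\langle\cdot,\cdot\rangle_\rho$ and fixes $\rho$. Expanding in eigenoperators of $\mathrm{ad}$, and using $\int e^{i\nu t}\,dt/\cosh2\pi t=1/(2\cosh(\nu/4))$, gives the Dirichlet form (compare [10])
$$-\langle X,\mathcal L_bX\rangle_\rho=\sum_j\int\|[A_j(it),X]\|_\rho^2\,\frac{dt}{\cosh2\pi t}.$$

Let $d_b=\|e^{t_*\mathcal L_b^\dagger}((H-\rho(H))\rho)\|_1$. By duality $d_b=\operatorname{tr}(F_0\rho(H-\rho(H)))$, where $F_0$ is the image of a Hermitian contraction under $e^{t_*\mathcal L_b}$. Thus $\|F_0\|\le1$, and its Dirichlet form is at most $1/t_*$.

On $\Omega$, $A_j(z)$ is bounded for $|\operatorname{Re}z|\le(1+a)/2$, because it is obtained from $\gamma_j(\pm a)$ by a Schwartz multiplier. The bounded analytic function $[A_j(z),F_0]$ has mean square $O(1/t_*)$ on $i[-1,1]$ in the norm $\|\cdot\|_\rho$. By the two-constants theorem it is $O(t_*^{-c})$ at $z=\pm\frac12$. Since $\gamma_j=A_j(\frac12)+A_j(-\frac12)$, we get $\|[\gamma_j,F_0]\|_\rho=O(t_*^{-c})$.

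Put $F_1=\pi^{-1/2}\int e^{-t^2}F_0(it)\,dt$ and $F=\frac12(F_1-\rho(F_1))1_\Omega$. Then $\|F\|_{\rm an}\le2$. By Section 3.1, $F$ is admissible when $t_*$ is a large power of $N$. Moreover $d_b=2\operatorname{tr}(F\rho H)$ on $\Omega$. Since $0\le d_b\le2\|H\|$, Theorem 2 and the lower tail bound for $Z$ give $\mathbb Ed_b\le N^{-(q-3)/2+o(1)}$.

For $b_m=m\beta/n_*$, Taylor's formula at $b=b_m$ gives, in trace norm,
$$\rho_{b_{m-1}}-\rho_{b_m}=m^{-1}(H-\rho(H))\rho+O(\|H_{\rm SYK}\|^2/n_*^2).$$
Channels contract the trace norm, so the errors add:
$$\mathbb E\|\sigma-\rho_\beta\|_1\le\sum_{m\le n_*}\frac{\mathbb Ed_{b_m}}m+\frac{CN^2}{n_*}\le N^{-(q-3)/2+o(1)}.\qquad∎$$

## 4. The cavity estimate

The next lemma bounds correlations with slow observables by expectations in a single state. The point is that $F$ may depend on $l$, while $\sigma$ may not. The proof is a monogamy argument in the spirit of Brandão and Harrow [11].

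**Lemma 3.** *In the setting of Section 3.1, let $X_1,\dots,X_n$ be Hermitian, with $\|X_l\|_{\rm an}\le\frac12$ and $r(X_l)=O_*(\delta)$ for every $\delta$-slow $F$. For every integer $M\ge1$,*
$$\frac1n\sum_l\sup_{F\ \delta\text{-slow}}\langle F,X_l\rangle_\rho^2\le4\sup_{\sigma}\frac1n\sum_l\sigma(X_l)^2+\frac{4n}M+M^2O_*(\delta).$$

*Proof.* Consider the measurement with Kraus operators $B_{l,\pm}=((1\pm X_l)/2n)^{1/2}$, and its channel $\mathcal M(Y)=\sum BYB$. Put $\rho'=\mathcal M\rho$. The Petz recovery map, in the Heisenberg picture, is
$$\mathcal RY=\rho'^{-1/2}\mathcal M(\rho^{1/2}Y\rho^{1/2})\rho'^{-1/2}.$$
It is unital and completely positive, and $\langle Y,\mathcal MY'\rangle_\rho=\langle\mathcal RY,Y'\rangle_{\rho'}$. Hence $\mathcal P=\mathcal M\mathcal R$ is self-adjoint for $\langle\cdot,\cdot\rangle_\rho$, with spectrum in $[0,1]$.

The power series of the square root and (5), applied to $2X_l$, give $r(\sqrt{1\pm X_l})=O_*(\delta)$. By (4) and (7), each of $\langle F,\mathcal MF\rangle_\rho$ and $\rho(\mathcal M(F^2))$ equals $\|F\|_\rho^2+O_*(\delta)$. Also $\|F\|_{\rho'}^2\le\rho(\mathcal M(F^2))$. Therefore
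$$\langle F,\mathcal PF\rangle_\rho=\|\mathcal RF\|_{\rho'}^2\ge2\langle F,\mathcal MF\rangle_\rho-\|F\|_{\rho'}^2\ge\|F\|_\rho^2-O_*(\delta).$$
So $\|F-\mathcal PF\|_\rho=O_*(\delta)$. With $Y_l=M^{-1}\sum_{m=0}^{M-1}\mathcal P^mX_l$, this gives
$$|\langle F,X_l\rangle_\rho|\le\rho(Y_l^2)^{1/2}+MO_*(\delta).$$

Now run $M$ rounds of measurement followed by recovery, starting from $\rho$. Let $y_l$ be $n/M$ times the sum of the signs of the outcomes with label $l$. The operator $Y_l$ is the first moment of $y_l$ under the POVM of the whole record. Kadison's inequality therefore gives $\rho(Y_l^2)\le\mathbb Ey_l^2$, with expectation over the record.

Let $\bar\sigma$ be the average of the conditional states before the $M$ rounds. Then $y_l-\bar\sigma(X_l)$ is a sum of martingale differences, with second moment at most $n/M$. The random state $\bar\sigma$ does not depend on $l$. Averaging over $l$ proves the claim. ∎

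**Time ordering.** Let $\psi_j(\tau)$, $\tau\in[0,1]$, be formal anticommuting symbols. Define a linear map $\mathsf T$ by
$$\mathsf T\,\psi_{j_1}(\tau_1)\cdots\psi_{j_n}(\tau_n)=\gamma_{j_1}(\tau_1)\cdots\gamma_{j_n}(\tau_n)\qquad(\tau_1>\dots>\tau_n),$$
averaging over all ways of breaking ties. Put
$$\langle W\rangle_F=\mathbb E\operatorname{tr}(Fe^{-H}\mathsf TW)/\mathbb EZ.$$
By Hölder's inequality, $|\langle W\rangle_F|\le1$ for monomials when $\|F\|\le1$.

A *chord* is $\mathcal Q(\tau,\tau')=N^{-1}\sum_j\psi_j(\tau)\psi_j(\tau')$. Let $\Psi_I(\tau)=i^{q/2}\prod_{l\in I}\psi_l(\tau)$. Let $\Psi_I^j(\tau,\tau')$ be the same product with $\psi_j(\tau)$ replaced by $\psi_j(\tau')$.

**Proposition 4.** *Let $W$ be a product of at most $\log N$ chords, none involving the time $\tau$. Put*
$$\Theta=s\sum_{I\ni j}\Big(g_I+s\int_0^1\Psi_I(u)\,du\Big)\Psi_I^j(\tau,\tau')\,W.$$
*Then $\langle\Theta\rangle_1=0$. If $C_0$ is large, then $|\langle\Theta\rangle_F|\le CN^{-(q-1)/2}$ for every admissible $F$.*

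*Proof.* **Step 1: remove site $j$.** Write $H=H_0+V(\xi)$, where $\xi=(g_I)_{I\ni j}$ and $V=V_j$. Let $Z_0$ and $\rho_0$ belong to $H_0$, and put $T(\xi)=e^{-H}\mathsf T\Theta/Z_0$.

By Duhamel's formula, differentiation in $g_I$ inserts $-s\int\Psi_I(u)\,du$. Gaussian integration by parts thus gives $\mathbb E_\xi T=0$, which is the first claim. Reversing the sign of $\gamma_j$ shows that $T(-\xi)=\gamma_jT(\xi)\gamma_j$.

Condition on $H_0$. We may assume $\mathbb P(\Omega\mid H_0)\ge\frac12$, since the other $H_0$ have probability at most $2e^{-N}$. On $\Omega$, the Dyson series bounds $e^{zH_0}e^{-zH}$ and its inverse by $C$ for $z\in[-a,a]$. Also $|\log(Z/Z_0)|\le C$. So the norms $\|\cdot\|_{\rm an}$ for $H$ and $H_0$ are equivalent, and
$$\|D\|_{\rho_0}\le\|\rho_0^aD\rho_0^a\|_{1/(2a)}\le C\|\rho^aD\rho^a\|_{1/(2a)}.$$
By (4), an admissible $F$, divided by a constant, is $\delta$-slow for $H_0$, where $\delta=O_*(N^{-C_0})$.

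For the rest of the proof, evolutions, norms and slowness refer to $H_0$. They do not depend on $\xi$. The function $v(\xi)=\|V(\xi)\|_{\rm an}$ is $C$-Lipschitz and is at most a constant $C_1$ on $\Omega$. Hence $\mathbb E_\xi e^{Cv}=O(1)$ for each fixed $C$.

**Step 2: pass to real time.** Expand $T$ in its Dyson series in $V$. This gives thermal words for $\rho_0$ with $O(\log N)$ letters $\gamma_l$ and some letters $V$. The explicit factors $g_I$ in $\Theta$ combine into one letter $V$. Since $s^2\binom{N-1}{q-1}\le C$, the words with $m$ letters $V$ have total absolute weight at most $C(m+1)/m!$.

Apply (3) to each word and replace $U\rho_0U'$ by $U'U$. Call the result $X(\xi)$, and set
$$\bar X(\xi)=\tfrac12\big(X(\xi)+X(-\xi)\big)-\mathbb E_\xi X.$$
By (5)–(7), $\operatorname{tr}(FT(\xi))=\langle F,X(\xi)\rangle_{\rho_0}+e^{Cv}O_*(\delta)$ for every $\xi$ and every $\delta$-slow $F$. By (3) and (4), applied to $D=\gamma_jF\gamma_j-F$, the left side is even in $\xi$ up to the same error. For fixed $F$ it has mean zero. Consequently
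$$\operatorname{tr}(FT(\xi))=\langle F,\bar X(\xi)\rangle_{\rho_0}+e^{Cv}O_*(\delta).\tag{9}$$
The same estimates give $\|\bar X\|_{\rm an}\le N^Ce^{Cv}$ and $r(\bar X)\le e^{Cv}O_*(\delta)$.

**Step 3: a fixed state.** We claim that for all matrices $A,B$,
$$\sum_{I,I'\ni j}|\operatorname{tr}(A\Gamma_IB\Gamma_{I'})|^2\le CN^{q-1}\|A\|_1^2\|B\|^2.\tag{10}$$
By convexity, take $A=|\phi\rangle\langle\chi|$ with unit vectors. Put $P_\phi=\sum_{I\ni j}\Gamma_I|\phi\rangle\langle\phi|\Gamma_I$. The sum is then
$$\operatorname{tr}(P_\chi BP_\phi B^\dagger)\le\|B\|^2\|P_\chi\|_2\|P_\phi\|_2.$$
A given set of size $2m$ is the symmetric difference of $O(N^{q-1-m})$ pairs $I,I'\ni j$. So (1) gives $\|P_\phi\|_2^2=\sum_{I,I'}|\langle\phi|\Gamma_I\Gamma_{I'}|\phi\rangle|^2\le CN^{q-1}$, which proves (10).

Fix a state $\sigma$ independent of $\xi$, and let $f(\xi)=\sigma(\bar X(\xi))$. This function is even and centered, so both $f$ and $\nabla f$ have mean zero. Two applications of the Gaussian Poincaré inequality give $\mathbb E|f|^2\le\mathbb E\|\nabla^2f\|_{\rm HS}^2$.

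Each word in $X$ is a product of copies of $V$ and of unitaries independent of $\xi$. Two derivatives replace two copies of $V$ by $s\Gamma_I$ and $s\Gamma_{I'}$. By (10), $\|\nabla^2f\|_{\rm HS}\le Cs^2N^{(q-1)/2}e^{Cv}$. Hence
$$\sup_\sigma\mathbb E_\xi|\sigma(\bar X)|^2\le CN^{-(q-1)}.\tag{11}$$

**Step 4: all slow observables at once.** Draw independent copies $\xi_1,\dots,\xi_n$. Let $X_l$ be the real part of $N^{-C}\bar X(\xi_l)1_{v(\xi_l)\le C_1}$. The imaginary part is treated in the same way. The matrix Hoeffding inequality, applied to $X_l\otimes X_l$ in dimension $2^N$, gives
$$\mathbb E\sup_\sigma\frac1n\sum_l\sigma(X_l)^2\le\sup_\sigma\mathbb E\,\sigma(X_1)^2+C\sqrt{N/n}.$$
Take expectations in Lemma 3 and use (11):
$$\mathbb E_\xi\Big[1_{v\le C_1}\sup_F|\langle F,\bar X\rangle_{\rho_0}|^2\Big]\le CN^{-(q-1)}+N^C\Big(\sqrt{N/n}+\frac nM+M^2O_*(\delta)\Big).$$
Choose $n$, then $M$, then $1/\delta$ to be large powers of $N$. By (9), $\mathbb E_\xi|\operatorname{tr}(F(g)T)|\le CN^{-(q-1)/2}$. Multiply by $Z_0$ and average over $H_0$, using $\mathbb EZ_0\le\mathbb EZ$ from Jensen's inequality. ∎

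## 5. The Schwinger–Dyson equations

Let $S(\tau,\tau')=\operatorname{sgn}(\tau-\tau')$. Let $W=\prod_{l\le k}\mathcal Q(\tau_l,\tau_l')$ with $k\le\log N$, and let $W_l$ omit the $l$th factor. For distinct times,
$$\begin{aligned}\langle\mathcal Q(\tau,\tau')W\rangle_F={}&S(\tau,\tau')\langle W\rangle_F+b^2\iint S(\tau,v)\langle\mathcal Q(v,u)^{q-1}\mathcal Q(u,\tau')W\rangle_F\,dv\,du\\&+\frac1N\sum_l\big\langle\big(S(\tau,\tau_l')\mathcal Q(\tau',\tau_l)-S(\tau,\tau_l)\mathcal Q(\tau',\tau_l')\big)W_l\big\rangle_F+\mathrm{err}.\end{aligned}\tag{12}$$
Here $\mathrm{err}=0$ for $F=1$, and $|\mathrm{err}|\le CN^{-(q-1)/2}$ for admissible $F$.

To prove (12), denote its left side by $f(\tau)$ and use
$$f(\tau)=\tfrac12(f(0)+f(1))+\tfrac12\int S(\tau,v)\,df(v).$$
The boundary term is an average of traces of $[F,\gamma_j]$ against thermal words. By (3) and (4) it is $O_*(N^{-C_0})$. The jumps of $f$ come from $\{\gamma_j,\gamma_l\}=2\delta_{jl}$ and give the first and third terms.

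Between jumps, $[H,\gamma_j]=-2\gamma_jV_j$ gives
$$f'(v)=\frac{2s}N\sum_j\sum_{I\ni j}\langle g_I\Psi_I^j(v,\tau')W\rangle_F.$$
Apply Proposition 4 and the identity
$$\frac{s^2}N\sum_j\sum_{I\ni j}\Psi_I(u)\Psi_I^j(v,\tau')=-b^2\mathcal Q(v,u)^{q-1}\mathcal Q(u,\tau'),\tag{13}$$
which is exact because $\psi_l(u)^2=0$. This gives the second term.

We identify a function $G$ on $(0,1)$ with the kernel $G(\tau-\tau')$, extended antiperiodically, and write $\circ$ for composition of kernels. The Schwinger–Dyson equation is
$$G=S+b^2S\circ G^{q-1}\circ G.\tag{14}$$
He [4] derived it rigorously, and concentration around its solution is developed in [5] for $q=4$. We need a version that allows a perturbation of $H$, and we include a proof.

**Proposition 5.** *Equation (14) has a unique solution of the form $G_b(\tau)=\int e^{-\tau\omega}\mu(d\omega)$, where $\mu$ is a probability measure with $\mu(-d\omega)=e^{-\omega}\mu(d\omega)$. It extends analytically to $-a<\operatorname{Re}z<1+a$, where it is bounded by $2$ and continuous in $b$.*

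*Fix $t\in\mathbb R$ and $|z_0|\le1$. Put $O=|Q(it,0)-z_0|^2$ and $K=H-\lambda O$. If $b=b_N\to b_\infty$ and $0\le\lambda\le N^{1/4}$, then*
$$\frac{\mathbb E\operatorname{tr}(e^{-K}O)}{\mathbb E\operatorname{tr}e^{-K}}\to|G_{b_\infty}(it)-z_0|^2.$$

*Proof.* **Uniqueness.** For $\nu\in(2\mathbb Z+1)\pi$, write the Fourier coefficients $\int_0^1e^{i\nu\tau}(\cdot)\,d\tau$ of $G$ and $b^2G^{q-1}$ as $ix_\nu$ and $iy_\nu$. Both $x_\nu$ and $y_\nu$ are real. The integral representation gives $\nu x_\nu\ge0$, and (14) reads $x_\nu(\nu/2+y_\nu)=1$. For two solutions, Parseval's identity gives
$$0\le b^2\int(G-\tilde G)(G^{q-1}-\tilde G^{q-1})=-\sum_\nu x_\nu\tilde x_\nu(y_\nu-\tilde y_\nu)^2\le0.$$
So they coincide. This argument used only (14) and $\nu x_\nu\ge0$.

**The perturbation is invisible locally.** Let $\omega_N(A)=\mathbb E\operatorname{tr}(e^{-K}A)/\mathbb E\operatorname{tr}e^{-K}$. Since $\|\lambda O\|\le4N^{1/4}$, the complement of $\Omega$ has exponentially small weight, and we discard it.

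Lemma 2 gives $\|[O,\gamma_j(iu)]\|=O(\eta)$ for bounded $u$. Since $\partial_{g_I}\gamma_j(it)=is\int_0^t[\Gamma_I(iu),\gamma_j(it)]\,du$, it also gives $\|\partial_{g_I}O\|=O(s\eta)$. Because $\lambda\eta\to0$, we have three consequences:

- The evolutions of $\gamma_j$ under $K$ and $H$ differ by $o(1)$ at bounded real times.
- $\|[K,\gamma_j]\|\le C$.
- For fixed $k$, identity (12) holds for $K$ and $F=1$ with error $o(1)$.

From now on, evolve with $K$.

**The real-time limit.** Pass to a subsequence on which all real-time chord moments converge. By Lemma 2, chords can be uncrossed and commuted at a cost $o(1)$. The limits therefore define a state on a commutative C\*-algebra. So they are the moments of a random Lipschitz positive-definite kernel $\mathcal G(t,t')$ with unit diagonal.

For $A=Q(it,it')$, a limit of $\omega_N(A(z)A^\dagger)$ is bounded and analytic in $0<\operatorname{Re}z<1$, and continuous up to the boundary. Cyclicity of the trace and asymptotic commutativity make its two boundary values equal. It extends to a bounded entire function and is constant. Hence $\mathcal G$ is almost surely translation invariant:
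$$\mathcal G(t,t')=\int e^{-i(t-t')\omega}\mu(d\omega)$$
for a random probability measure $\mu$.

Similarly, for each polynomial $P$ in $\mathcal G$, the functions $\mathbb E[P\mathcal G(t,0)]$ and $\mathbb E[P\mathcal G(0,t)]$ are the two boundary values of one bounded analytic function on this strip. Taking Fourier transforms gives $\mu(-d\omega)=e^{-\omega}\mu(d\omega)$ almost surely. Put $G(z)=\int e^{-z\omega}\mu(d\omega)$.

**Imaginary time.** In a time-ordered chord moment, multiply all times by $z$, keeping the operator order fixed. The resulting functions are analytic, bounded and equicontinuous on $0\le\operatorname{Re}z\le1$. We have identified their limit on the imaginary axis, and this determines it on the strip. So the time-ordered moments converge to $\mathbb E\prod_lG(\tau_l-\tau_l')$.

By (12), the difference of the two sides of (14) is orthogonal to every polynomial in $G$. It therefore vanishes almost surely. By uniqueness, $G$ is deterministic. This proves existence and the limit formula.

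For $\lambda=0$, the function $\rho(Q(z,0))$ is symmetric under $z\mapsto1-z$, and on $\Omega$ it is bounded by $2$ for $-a\le\operatorname{Re}z\le1+a$. Montel's theorem gives the extension. Compactness and the uniqueness argument give continuity in $b$. ∎

## 6. The rough bound

Write $G=G_b$. Define the centered chord $\Delta(\tau,\tau')=\mathcal Q(\tau,\tau')-G(\tau-\tau')$, and
$$m_k=\sup\Big|\Big\langle\prod_{l=1}^k\Delta(\tau_l,\tau_l')\Big\rangle_F\Big|,$$
with the supremum over distinct times. Values at tied times are averages of limits of such values, so they obey the same bound.

**Lemma 6.** *Fix $\varepsilon>0$. Outside a negligible event, for all $|t|,|t'|\le1$ and all $U$ with $\|U\|_{\rm an}\le N^C$,*
$$\big\|\big(Q(it,it')-G(it-it')\big)U\rho^{1/2}\big\|_2\le\varepsilon\|U\rho^{1/2}\|_2+\text{negligible}.$$

*Proof.* By time translation and a finite net, it suffices to treat $t'=0$ and one value of $t$. Let $O=|Q(it,0)-G(it)|^2$ and $\lambda=N^{1/4}$. Integrating Proposition 5 in $\lambda$ gives $\mathbb E\operatorname{tr}e^{-H+\lambda O}\le e^{o(\lambda)}\mathbb EZ$, uniformly in $b$. So $\operatorname{tr}e^{-H+\lambda O}\le e^{\varepsilon^2\lambda/2}Z$ outside a negligible event.

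The Gibbs variational principle now gives $\lambda\sigma(O)\le D(\sigma\|\rho)+\varepsilon^2\lambda/2$ for every state $\sigma$, where $D$ is relative entropy. In particular, $\sigma(O)\le\varepsilon^2$ whenever $\sigma\le e^{C\log^2N}\rho$.

Take a smooth compactly supported $\chi$ with $\sum_{m\in\mathbb Z}\chi(\cdot-m)=1$, and put $U_m=\chi(\mathrm{ad}-m)U$. Writing $U_m(z)$ as a multiplier applied to $U(\pm a)$ gives
$$\|U_m(z)\|\le Ce^{zm-a|m|}\|U\|_{\rm an}\qquad(z=0,\tfrac12).$$
Thus $U'=\sum_{|m|\le\log^2N}U_m$ differs negligibly from $U$, and $U'\rho U'^\dagger\le e^{C\log^2N}\rho$. If $\|U'\rho^{1/2}\|_2\le e^{-\log^2N}$, there is nothing to prove. Otherwise apply the previous paragraph to the state proportional to $U'\rho U'^\dagger$. ∎

**Proposition 7.** *For each $\varepsilon>0$ and large $N$, we have $m_k\le\varepsilon^k$ for all $1\le k\le\log N$ and all measurable $F$ with $\|F\|\le1$.*

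*Proof.* Take $\varepsilon<\frac12$, and work on $\Omega$ and the event of Lemma 6. The complement contributes negligibly.

First consider $k$ centered chords at real times in $[-1,1]$, with their endpoints interleaved in any order. Give each chord its own ancilla. More generally, allow an expression $W$ containing $p\le k$ intact centered chords and some spectators. A spectator is an endpoint of another chord, or a nested graded commutator of such endpoints. There are at most $2k$ endpoints in all, and all ancillas are evaluated in $|0\rangle$. If $W$ contains $d$ commutators in total, we claim that
$$\|W\rho^{1/2}\|_2\le\eta^d(2\varepsilon)^p+\text{negligible}.$$

For $p=0$ this follows from Lemma 2. For $p>0$, move the two endpoints of one intact chord to the far left. The main term is $(Q-G)W'$, where $W'$ has $p-1$ intact chords and $\|W'\|_{\rm an}\le C^k$. Lemma 6 applies to it.

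Each of the at most $4k$ transpositions produces an expression with $d+1$ commutators and at least $p-2$ intact chords. The induction closes because
$$\varepsilon(2\varepsilon)^{p-1}+4k\eta(2\varepsilon)^{p-2}\le(2\varepsilon)^p.$$
The recursion has at most $(Ck)^k$ terms, so the accumulated error is still negligible.

Now take a product of $k$ centered chords at imaginary times. Multiply all times by $z$, including the arguments of $G$, and keep the operator order fixed. Call the result $W(z)$, and let $f(z)=\operatorname{tr}(F\rho W(z))$.

On $0\le\operatorname{Re}z\le1+a/2$, Hölder's inequality gives $|f|\le6^k$. When $\operatorname{Re}z>1$, we first absorb the excess evolution into the letters, using $\|\gamma_j\|_{\rm an}\le2$. On $i[-1,1]$, the claim applied to $W(z)^\dagger$ gives $|f|\le2(2\varepsilon)^k$. The two-constants theorem gives $|f(1)|\le(C\varepsilon^c)^k$, with $c,C$ independent of $\varepsilon$. Since $\varepsilon$ is arbitrary, the proposition follows. ∎

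## 7. The improved bound

Put $w=G^{q-2}$, which is bounded above and away from zero. On antisymmetric kernels define the ladder operator [12]
$$\mathcal K_bY=(q-1)b^2\,G\circ(wY)\circ G.$$
It is self-adjoint and Hilbert–Schmidt on $L^2(w)$, and it commutes with rotations of the time circle. Its integral kernel with respect to $w$ is $\frac12(q-1)b^2$ times
$$\mathcal C^0(\tau,\tau';u,u')=G(\tau-u')G(\tau'-u)-G(\tau-u)G(\tau'-u').$$

### 7.1 A self-improving inequality

**Lemma 8.** *Suppose $1-\mathcal K_b$ is invertible. The following hold, with constants depending on the norm of the inverse.*

1. *For admissible $F$ and fixed $k$, $m_k\le N^{-(q-1)/2+o(1)}$.*
2. *For $F=1$ and distinct times, $N\langle\Delta(\tau,\tau')\Delta(u,u')\rangle_1$ converges to $\mathcal C_b:=(1-\mathcal K_b)^{-1}\mathcal C^0$.*

*Proof.* By linearity, (12) holds when $W$ is a product of $k-1$ centered chords, with its error multiplied by at most $2^k$. Put $Y(\tau,\tau')=\langle\Delta(\tau,\tau')W\rangle_F$ and substitute $\mathcal Q=G+\Delta$. In the first line of (12), the terms of order zero cancel by (14). The linear terms are
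$$Y-b^2S\circ G^{q-1}\circ Y-(q-1)b^2S\circ(wY)\circ G.$$
Composing on the left with $1+b^2G\circ G^{q-1}$ turns this into $(1-\mathcal K_b)Y$, again by (14). Since $\mathcal K_b$ maps $L^2$ to $L^\infty$, the inverse of $1-\mathcal K_b$ is also bounded on $L^\infty$. Therefore
$$m_k\le C\Big(\sum_{l=k+1}^{k+q-1}m_l+\frac{k-1}N(m_{k-1}+m_{k-2})+2^kN^{-(q-1)/2}\Big),\tag{15}$$
where $m_{-1}=0$ and the last term is absent for $F=1$.

Choose $R>1$ with $C\sum_{l\ge1}R^{-l}\le\frac14$. Let $k_*=\lfloor\kappa\log N\rfloor$ with $0<\kappa<\frac12$, and put $m_*=\max_{1\le k\le k_*}R^km_k$. Proposition 7, with $\varepsilon$ small in terms of $R$ and $\kappa$, gives $R^lm_l\le N^{-q}$ for $k_*<l<k_*+q$. So (15) yields
$$m_*\le\tfrac12m_*+N^{-q}+Cm_0/N+C(2R)^{k_*}N^{-(q-1)/2}.$$
For admissible $F$ we have $m_0=0$. Since $\kappa$ can be arbitrarily small, this proves part 1.

For $F=1$ we obtain $m_1,m_2=O(1/N)$. Repeating the argument with the maximum over $3\le k\le k_*$ gives $m_k=O(N^{-2})$ for each fixed $k\ge3$. The equation for $k=2$ then reads $(1-\mathcal K_b)NY=\mathcal C^0+o(1)$, which proves part 2. ∎

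### 7.2 A continuity argument

**Lemma 9.** *The inverse of $1-\mathcal K_b$ exists and is bounded uniformly for $b\in[0,\beta]$.*

*Proof.* After conjugation by $w^{1/2}$, the operators $\mathcal K_b$ depend continuously on $b$ in Hilbert–Schmidt norm, and $\mathcal K_0=0$. It suffices to show that $1$ is never an eigenvalue. Suppose it first becomes one at $b_c>0$. For $b<b_c$, all eigenvalues are below $1$ and Lemma 8 applies.

**A sum rule.** Fix $0<u<a$, and let $A=Q(u/2,-u/2)$, which is Hermitian. The function $f(\tau)=\rho(A(\tau)A)$ is convex and has $f(0)=f(1)$. On $\Omega$, (2) and Cauchy's estimate give
$$|f'(\tau)|\le f'(1)-f'(0)=\rho([A,[H,A]])\le C/N.$$
For $u<\tau<1-u$, $f(\tau)$ is the time-ordered expectation of $\mathcal Q(\tau+u,\tau)\mathcal Q(u,0)$. Centering the chords changes it by a quantity independent of $\tau$. So Lemma 8 shows that
$$\tau\mapsto\mathcal C_b(\tau+u,\tau;u,0)\ \text{ has oscillation at most }C\text{ on }(u,1-u),\tag{16}$$
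uniformly in $b<b_c$.

**The divergent part.** The kernel $\mathcal C_b$ is a positive multiple of the kernel of $\mathcal K_b(1-\mathcal K_b)^{-1}$. Its Hilbert–Schmidt norm diverges as $b\uparrow b_c$. Divided by this norm, it converges along a subsequence to a nonzero positive semidefinite kernel $P$ with range in $\ker(1-\mathcal K_{b_c})$. The convergence is uniform, because
$$\mathcal K(1-\mathcal K)^{-1}=\mathcal K+\mathcal K^2+\mathcal K\big[\mathcal K(1-\mathcal K)^{-1}\big]\mathcal K$$
and the kernel of $\mathcal K_b$ is bounded and uniformly continuous in $b$.

Since $P$ commutes with rotations, it is a finite sum $\sum_lY_l\otimes\bar Y_l$ of nonzero eigenfunctions of the form
$$Y_l(\tau,\tau')=e^{i\omega_l\tau'}y_l(\tau-\tau'),\qquad\omega_l\in2\pi\mathbb Z.$$
No $\omega_l$ is zero. Indeed, in that sector
$$\langle Y,\mathcal KY\rangle_{L^2(w)}=-(q-1)b^2\sum_\nu x_\nu^2|\widehat{wy}(\nu)|^2\le0.$$
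By (16), $\sum_le^{i\omega_l\tau}|y_l(u)|^2$ is constant for $\tau$ in an interval. This trigonometric polynomial has no constant term, so it vanishes. Hence every $y_l$ vanishes on $(0,a)$.

**Unique continuation.** It remains to show that $y_l$ is analytic on $(0,1)$. The eigenvalue equation is
$$y=(q-1)b_c^2\,G*(e^{i\omega\cdot}G)*(wy),$$
where
$$(f*y)(z)=\int_0^zf(z-v)y(v)\,dv-\int_z^1f(1+z-v)y(v)\,dv.$$
With straight integration paths, the same operator acts on the algebra $\mathcal A$ of functions that are continuous on the closed disc with diameter $[0,1]$ and analytic inside. It is compact there, since $G$ is analytic near the closed strip $0\le\operatorname{Re}z\le1$. It is also compact on $L^2[0,1]$, in which $\mathcal A$ is dense.

By density, the cokernel of $1-\mathcal K$ on $\mathcal A$ is at least as large as on $L^2$. Both Fredholm indices are zero, so the two kernels coincide. Thus $y_l\in\mathcal A$, which forces $y_l=0$. This is a contradiction. ∎

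### 7.3 Proof of Theorem 2

Use $H=q^{-1}\sum_jV_j$, and apply Proposition 4 with $W=1$ and $\tau'=\tau$. By (13),
$$\frac{\mathbb E\operatorname{tr}(Fe^{-H}H)}{\mathbb EZ}=-\frac{b^2N}q\int_0^1\langle\mathcal Q(u,\tau)^q\rangle_F\,du+O(N^{-(q-3)/2}).$$
Expand $\mathcal Q=G+\Delta$. The constant term vanishes because $\rho(F)=0$. By Lemmas 8 and 9, the other terms contribute at most
$$CN\sum_{k=1}^qm_k\le N^{-(q-3)/2+o(1)}.$$
This proves Theorem 2, and with it Theorem 1. ∎
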